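\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\ind}{\mathbf{1}}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bE}{\mathbf E}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\gep}{\varepsilon}

\begin{document}

\title{A ballot theorem for arbitrary steps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to absolute multiplicative constants, the probability that the partial sums of $n$ arbitrary real numbers, taken in uniformly random order, stay above a given level. It is the exponential of minus the expected time spent below that level, where time $k$ has weight $n/(k(n-k))$.
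We deduce estimates for random walks and L\'evy processes with no assumption of moments, symmetry or scaling. They concern the transition kernel killed outside a half-space and the tail of first passage times, and their constants depend only on the logarithm of a doubling ratio of the free process. In particular they apply in the Cauchy domain of attraction, where the usual factorization of the killed kernel through survival probabilities fails. The main tool is a sieve estimate for the cycles of a random permutation.
\end{abstract}

\maketitle

\section{Introduction}

The probability that a random walk stays in a half-line has mostly been computed for one class of step distributions at a time: skip-free steps, finite variance, strictly stable limits, and, in Berger's notes \cite{Ber}, the Cauchy domain of attraction, where the answers look unlike the others. We show here that a single formula covers all step distributions, up to multiplicative constants. It is a statement about permutations of $n$ real numbers, and it makes no assumption on these numbers.

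\subsection{Setting and notation}

Given exchangeable real random variables $X_1,\dots,X_n$, put $S_0=0$ and $S_k=X_1+\dots+X_k$. For $x,y\ge0$ let
\[
\tau_x^-=\inf\{k\,;\,S_k<-x\},\qquad \tau_y^+=\inf\{k\,;\,S_k>y\},\qquad \inf\emptyset=+\infty .
\]
Our estimates are expressed through the truncated mean passage times
\begin{equation}\label{def:h}
h_n^-(x)=\frac1n\,\bE[\tau_x^-\wedge n],\qquad h_n^+(y)=\frac1n\,\bE[\tau_y^+\wedge n],
\end{equation}
or through the following sums, which involve one-dimensional marginals only:
\begin{equation}\label{def:lambda}
\lambda_n^-(x)=\sum_{k=1}^{n-1}\frac1k\,\bP(S_k<-x),\qquad
\lambda_n^+(y)=\sum_{k=1}^{n-1}\frac1k\,\bP(S_k>y).
\end{equation}

We consider two models. In the \emph{urn}, a vector $v=(v_1,\dots,v_n)\in\bbR^n$ is fixed and $X_i=v_{\sigma(i)}$, where $\sigma$ is a uniform permutation of $[n]=\{1,\dots,n\}$. We then write $\bP_v,\bE_v,h_v^\pm,\lambda_v^\pm$, and we set $v(A)=\sum_{i\in A}v_i$ for $A\subset[n]$ and $s=v([n])$. In the \emph{random walk}, $(X_i)_{i\ge1}$ is i.i.d.\ with some law $\nu$.

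The letters $c,C$ denote absolute positive constants, which may change from line to line, and $A\asymp B$ means $cB\le A\le CB$. We write $A\asymp_\nu B$ when the constants may depend on $\nu$. For $K\ge1$, the notation $A\approx_K B$ stands for
\[
\frac{c}{\log(eK)}\,B\le A\le C\log(eK)\,B .
\]
The positive and negative parts of a real number $u$ are $u^+$ and $u^-$.

\subsection{Outline of the results and plan of the paper}

Section~\ref{sec:ballot} contains the main result, Theorem~\ref{thm:ballot}. It also contains the two statements from which it is derived: an approximate Wiener--Hopf factorization for the urn (Theorem~\ref{thm:WH}) and a sieve for random permutations (Theorem~\ref{thm:sieve}).

Section~\ref{sec:appli} gives the applications. Theorem~\ref{thm:kernel} estimates the kernel of a walk killed outside a half-space, and Theorem~\ref{thm:passage} estimates the tail of its first passage times. We then specialize to stable domains of attraction, Cauchy case included (Corollary~\ref{cor:stable}), and pass to L\'evy processes (Corollary~\ref{cor:levy}).

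In Section~\ref{sec:useful} we comment on the form of these results and prove two lemmas. The remaining proofs are in Sections~\ref{sec:sieve}--\ref{sec:walks}. All our results are two-sided bounds. They do not give asymptotic equivalents, and we have not tried to optimize the constants.

\section{The ballot theorem}\label{sec:ballot}

Bertrand's theorem \cite{Bertrand} says that if $v_i=\pm1$ and $s>0$, then $S_1,\dots,S_n$ are all positive with probability $s/n$. The cycle lemma extends this to integers $v_i\le1$, see \cite{DM,Tak}. Addario-Berry and Reed \cite{ABR} obtained the order $s/n$ for centered walks of finite variance, and showed that it can fail for other walks. They raised the question of what happens for general steps, and for permutations of a given collection of real numbers. The following theorem gives the order of magnitude for every collection.

\begin{theorem}\label{thm:ballot}
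Let $n\ge1$, $v\in\bbR^n$ and $x\ge0$, and suppose that $y:=x+s\ge0$. Then
\begin{equation}\label{eq:ballot}
\bP_v\big(x+S_k\ge0\text{ for all }k\le n\big)\asymp
\exp\Big(-\sum_{k=1}^{n-1}\frac{n}{k(n-k)}\,\bP_v(x+S_k<0)\Big).
\end{equation}
Both sides are also of the order of $h_v^-(x)\,h_v^+(y)$. The constants do not depend on $n$, $v$ or $x$.
\end{theorem}

Since $S_{n-k}$ has the law of $s-S_k$, we have $\bP_v(x+S_{n-k}<0)=\bP_v(S_k>y)$. Hence
\begin{equation}\label{eq:split}
\sum_{k=1}^{n-1}\frac{n}{k(n-k)}\,\bP_v(x+S_k<0)=\lambda_v^-(x)+\lambda_v^+(y).
\end{equation}

\begin{rem}
Take $x=0$ and $s>0$, and apply \eqref{eq:ballot} to the numbers $v_i-\gep$ with $\gep$ small. This gives the version with strict inequalities,
\[
\bP_v(S_1>0,\dots,S_n>0)\asymp\frac1n\exp\Big(\sum_{k=1}^{n-1}\frac1k\,\bP_v(0<S_k<s)\Big).
\]
Thus a family of urns has ballot probabilities of Bertrand's order $s/n$ if and only if the last sum equals $\log s+O(1)$.
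\end{rem}

\subsection{An approximate Wiener--Hopf factorization}

For a random walk stopped at an independent geometric time, the minimum and the final height above the minimum are independent. An urn has no Markov property, but a version of this fact survives. Let $J$ be uniform on $\{0,\dots,n-1\}$ and independent of $\sigma$, and put
\[
M_j=-\min_{0\le k\le j}S_k,\qquad U^-=M_J,\qquad U^+=S_J+M_J .
\]
By \eqref{def:h}, and by reversing the first $J$ steps for the second identity,
\begin{equation}\label{eq:marginals}
\bP_v(U^-\le x)=h_v^-(x),\qquad \bP_v(U^+\le y)=h_v^+(y).
\end{equation}

\begin{theorem}\label{thm:WH}
For all $n\ge1$, $v\in\bbR^n$ and $x,y\ge0$,
\[
\bP_v(U^-\le x,\ U^+\le y)\asymp \bP_v(U^-\le x)\,\bP_v(U^+\le y).
\]
Moreover $h_v^-(x)\asymp e^{-\lambda_v^-(x)}$ and $h_v^+(y)\asymp e^{-\lambda_v^+(y)}$.
\end{theorem}

\subsection{A sieve for the cycles of a permutation}

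Take a uniform permutation of $[n]$ and delete the cycle containing an independent uniform point. Let $\Pi$ be the collection of the remaining cycles, viewed as subsets of $[n]$.

\begin{theorem}\label{thm:sieve}
Let $f$ be any function from the subsets of $[n]$ to $[0,1]$, and let $f_k$ be its average over the subsets of size $k$. Then
\[
\Big|\log\bE\Big[\prod_{B\in\Pi}f(B)\Big]+\sum_{k=1}^{n-1}\frac{1-f_k}{k}\Big|\le21 .
\]
\end{theorem}

When $f(B)$ depends only on the size of $B$, estimates of this kind are classical, see \cite{Ford}. Here $f$ may depend on the elements of $B$ in an arbitrary way. Different cycles are then correlated, because they must be disjoint, and the expectation to be estimated can be as small as $1/n$.

\section{Applications: killed walks and first passage times}\label{sec:appli}

We now turn to random walks. For any step distribution, any $n\ge1$ and any $x,y\ge0$,
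\begin{equation}\label{eq:hiid}
h_n^-(x)\asymp e^{-\lambda_n^-(x)},\qquad h_n^+(y)\asymp e^{-\lambda_n^+(y)} .
\end{equation}
This is close to the classical Wiener--Hopf identities, and we obtain it in Section~\ref{sec:transfer}. It shows that all the estimates below can be written in terms of the marginals of the free walk. In this section $n\ge2$ and $m=\lfloor n/2\rfloor$.

\subsection{The killed kernel}

Let $\nu$ be a law on $\bbZ^d$ or $\bbR^d$ with a bounded density $p$ with respect to the counting or Lebesgue measure, and let $p_n=p^{*n}$. Let $H=\{w\,;\,w_d\ge0\}$, and for $x,y\in H$ let
\[
p_n^H(x,y)=\int_{H^{n-1}}p(w^1-x)\,p(w^2-w^1)\cdots p(y-w^{n-1})\,dw^1\cdots dw^{n-1}
\]
be the kernel of the walk killed outside $H$. The functions $h_n^\pm$ refer to the last coordinate of the walk. When $p_n(z)>0$, define the doubling ratio
\begin{equation}\label{def:K}
K_n(z)=1\vee\sup_w\frac{p_m(w)\wedge p_{n-m}(z-w)}{p_n(z)} .
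\end{equation}

\begin{theorem}\label{thm:kernel}
For every $d$, every such $\nu$, every $n\ge2$ and all $x,y\in H$ with $p_n(y-x)>0$,
\[
p_n^H(x,y)\approx_K p_n(y-x)\,h_n^-(x_d)\,h_n^+(y_d),\qquad\text{with }K=K_n(y-x).
\]
\end{theorem}

The ratio \eqref{def:K} is bounded wherever $p_n(z)$ is at least a constant times $\sup p_m$. For regular heavy tails it is bounded everywhere: this is the 3P inequality of Bogdan and Jakubowski \cite{BJ}. In all other situations the estimate is off by at most its logarithm.

Asymptotics of $p_n^H$ are known for walks attracted to a stable law without centering, see Vatutin and Wachtel \cite{VW} and Doney \cite{Don}, and finer results hold under moment assumptions \cite{DTW,GX}. These results are more precise than Theorem~\ref{thm:kernel} where they apply. We do not know of an earlier estimate that is uniform over all step distributions.

\subsection{First passage times and ladder epochs}

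\begin{theorem}\label{thm:passage}
Consider any real random walk. Let $n\ge2$ and $x\ge0$ be such that $\bP(S_n\ge-x)>0$. Then
\[
\bP(\tau_x^->n)\approx_K\bP(S_n\ge-x)\,h_n^-(x),\qquad\text{with }
K=1\vee\max_{k\in\{m,n-m\}}\frac{\bP(S_k\ge-x/2)}{\bP(S_n\ge-x)} .
\]
For the ladder epoch $T_-=\tau_0^-$, the lower bound holds without the logarithm:
\begin{equation}\label{eq:ladder}
\bP(T_->n)\ge c\,\bP(S_n\ge0)\exp\Big(-\sum_{k=1}^{n-1}\frac1k\,\bP(S_k<0)\Big).
\end{equation}
\end{theorem}

The closest general result we know is that of Kwa\'snicki, Ma\l ecki and Ryznar \cite{KMR} for L\'evy processes. Their upper bound is universal, and their matching lower bound requires a scaling property of the ladder time exponent. The factor $\bP(S_n\ge-x)$ is what allows Theorem~\ref{thm:passage} to include walks that tend to $-\infty$ in probability, such as the asymmetric Cauchy walks of \cite{Ber}.

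\subsection{Stable domains of attraction}

Take $X_1\in\bbZ$ and assume that, for some $\alpha\in(0,2)$, some slowly varying $L$ and some $c_\pm\ge0$ with $c_++c_-=1$,
\begin{equation}\label{eq:tail}
\bP(\pm X_1>u)=(c_\pm+o(1))\,L(u)u^{-\alpha}\qquad\text{as }u\to+\infty .
\end{equation}
As in \cite{Ber}, let $a_n$ satisfy $nL(a_n)a_n^{-\alpha}\to1$. Let $b_n$ be $0$ if $\alpha<1$, be $n\bE[X_1\ind_{\{|X_1|\le a_n\}}]$ if $\alpha=1$, and be $n\bE[X_1]$ if $\alpha>1$.

\begin{corollary}\label{cor:stable}
Assume \eqref{eq:tail}. The following estimates hold for all large $n$, uniformly in the integers $x,y\ge0$.

{\rm(i)} If $c_+>0$, then
\[
\bP(\tau_x^->n)\asymp_\nu n\,\bP\big(X_1>a_n+(x+b_n)^-\big)\,e^{-\lambda_n^-(x)} .
\]

{\rm(ii)} If $c_\pm>0$ and $\bP(X_1=\pm u)\sim c_\pm\alpha L(u)u^{-1-\alpha}$, then, with $r=a_n+|y-x-b_n|$,
\[
\bP(x+S_n=y,\ \tau_x^->n)\asymp_\nu\frac{nL(r)}{r^{1+\alpha}}\,e^{-\lambda_n^-(x)-\lambda_n^+(y)} .
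\]
\end{corollary}

For $\alpha=1$ and $x=0$, the tail in (i) was obtained in \cite[\S3.1]{Ber}, and sharpened by Kortchemski and Richier \cite{KR}, in cases where $b_n/a_n$ has a finite or infinite limit. The corollary does not require such a limit, and it holds for all starting and ending points.

\subsection{L\'evy processes}

Since the constants do not depend on $\nu$, the results pass to continuous time. For a L\'evy process $Y$, define $\tau^\pm$ and $h_t^\pm=t^{-1}\bE[\tau^\pm\wedge t]$ as above, from its last coordinate.

\begin{corollary}\label{cor:levy}
Let $t>0$.

{\rm(i)} For any real L\'evy process and any $x\ge0$ with $\bP(Y_t\ge-x)>0$,
\[
\bP\Big(\inf_{u\le t}Y_u\ge-x\Big)\approx_K\bP(Y_t\ge-x)\,h_t^-(x),\qquad
K=1\vee\frac{\bP(Y_{t/2}\ge-x/2)}{\bP(Y_t\ge-x)} .
\]

{\rm(ii)} Let $Y$ be a L\'evy process in $\bbR^d$ with bounded continuous densities $(p_u)_{u>0}$. The process killed outside $H$ has a transition density $p_t^H$ such that, for $x,y\in H$ and $z=y-x$ with $p_t(z)>0$,
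\[
p_t^H(x,y)\approx_K p_t(z)\,h_t^-(x_d)\,h_t^+(y_d),\qquad
K=1\vee\sup_w\frac{p_{t/2}(w)\wedge p_{t/2}(z-w)}{p_t(z)} .
\]
\end{corollary}

Factorizations of Dirichlet heat kernels have been proved under symmetry and scaling assumptions, also in domains other than half-spaces, see for instance \cite{BGR,CK,CKS}. As an example outside that setting, take an isotropic $\alpha$-stable process plus a constant drift $b$, with any $\alpha\in(0,2)$. Its density is comparable to $t(t^{1/\alpha}+|z-bt|)^{-d-\alpha}$, so $K$ is bounded in terms of $d$ and $\alpha$ only. Part (ii) is then a two-sided estimate, uniform in $t,x,y$ and $b$.

\section{Comments and preliminary estimates}\label{sec:useful}

\subsection{On the form of the results}

The factorizations in \cite{BGR,CK,CKS} can be written as the free kernel times two survival probabilities. Survival probabilities cannot replace $h_n^\pm$ in general. Indeed, take $\alpha=1$, $L$ constant and $c_+>c_->0$ in Corollary~\ref{cor:stable}(ii). By \cite[Thm.~3.2]{Ber},
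\[
\bP(\tau_0^->n)\,\bP(\tau_0^+>n)=n^{-1}(\log n)^{-1+o(1)} .
\]
On the other hand $p_n^H(0,0)/p_n(0)\ge1/n$, since every bridge has a non-negative cyclic shift.

The logarithm in the upper bounds of Theorems~\ref{thm:kernel} and~\ref{thm:passage} cannot be improved. Let $n$ be even and $1\le\theta\le n/2$. Let $X_1=-n$ with probability $\theta/n$, and $X_1=1$ otherwise. The events $\{S_n=n\}$, $\{S_n\ge0\}$ and $\{T_->n\}$ coincide. For $x=0$ and $y=n$, both theorems have $K=(1-\theta/n)^{-n/2}\le e^\theta$, while $h_n^-(0)\le1/\theta$.

\subsection{Two lemmas on exchangeable sequences}

The first lemma says that a symmetric conditioning has little effect on a small part of a sample. The entropy inequality in its proof is known: it is Han's inequality \cite{Han} for independent draws, and a special case of the entropy contraction of \cite{CGM} for draws without replacement. We include the short argument.

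\begin{lemma}\label{lem:entropy}
Let $\mathbf R$ be the law of $r$ draws, which are either i.i.d.\ or made uniformly without replacement from a finite set. Let $(\xi_1,\dots,\xi_r)$ be exchangeable, with law at most $K\mathbf R$. Then for $k\le r$, the total variation distance between the law of $(\xi_1,\dots,\xi_k)$ and the corresponding marginal of $\mathbf R$ is at most $\sqrt{k\log K/(2r)}$.
\end{lemma}

\begin{proof}
Write $D(\cdot\|\cdot)$ for relative entropy. Let $D_k$ be the entropy of the law of $(\xi_1,\dots,\xi_k)$ relative to the marginal of $\mathbf R$, so that $D_0=0$ and $D_k\le\log K$. We show that $k\mapsto D_k$ is convex. This gives $D_k\le\frac kr\log K$, and Pinsker's inequality concludes.

Given $\xi_1,\dots,\xi_k$, let $\gamma$ be the conditional law of $(\xi_{k+1},\xi_{k+2})$ and $\beta$ its common marginal. Let $\gamma_0,\beta_0$ be the same objects under $\mathbf R$. By the chain rule,
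\[
D_{k+2}-2D_{k+1}+D_k=\bE\big[D(\gamma\|\gamma_0)-2D(\beta\|\beta_0)\big].
\]
For i.i.d.\ draws the bracket equals $D(\gamma\|\beta\otimes\beta)\ge0$. For draws without replacement, with $N$ points left, it equals $D(\gamma\|\beta\otimes\beta)+\log(1-1/N)$. In that case $\gamma$ does not charge the diagonal, so
\[
D(\gamma\|\beta\otimes\beta)\ge-\log\Big(1-\sum_i\beta(i)^2\Big)\ge-\log(1-1/N).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:subadd}
For any exchangeable $X_1,\dots,X_n$, the functions $h_n^-$ and $h_n^+$ are subadditive on $[0,+\infty)$.
\end{lemma}

\begin{proof}
By symmetry we only treat $h_n^+$. For $y,y'\ge0$,
\[
n\big(h_n^+(y+y')-h_n^+(y)\big)=\sum_{i=0}^{n-1}\ \sum_{k<n-i}\bP(\tau_y^+=k,\ \tau_{y+y'}^+>k+i).
\]
On the event in this sum, the partial sums of $X_{k+1},\dots,X_{k+i}$ are at most $y'$. Let $G_i$ be the event that the partial sums of $X_{n-i+1},\dots,X_n$ are at most $y'$. Permuting the indices larger than $k$, we bound the summand by $\bP(\tau_y^+=k,\,G_i)$. The sum over $k$ is then at most $\bP(G_i)=\bP(\tau_{y'}^+>i)$, and the sum over $i$ is at most $nh_n^+(y')$.
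\end{proof}

\section{The sieve: proof of Theorem~\ref{thm:sieve}}\label{sec:sieve}

We add the cycles by decreasing length. Each length multiplies a partition function by a factor, which Lemma~\ref{lem:entropy} identifies up to a summable error.

\subsection{Decomposition according to cycle lengths}

The deleted cycle has a uniform length in $[n]$. Hence $\Pi$ can be sampled as follows: choose $J$ uniform in $\{0,\dots,n-1\}$, then a uniform subset of size $J$, then a uniform permutation of that subset.

A \emph{type} is a finitely supported sequence $\kappa=(\kappa_k)_{k\ge1}$ of non-negative integers. Let $e_k$ be the type of a single cycle of length $k$, and put
\[
|\kappa|=\sum_kk\kappa_k,\qquad w(\kappa)=\prod_k\frac1{k^{\kappa_k}\kappa_k!} .
\]
By Cauchy's formula, a uniform permutation of $|\kappa|$ points has type $\kappa$ with probability $w(\kappa)$. For $|\kappa|<n$, let $(B_i)$ be a uniformly chosen family of disjoint subsets of $[n]$, with $\kappa_k$ sets of size $k$ for each $k$. Set $F(\kappa)=\bE[\prod_if(B_i)]$. We have $F(0)=1$, and $F(\kappa+e_k)\le F(\kappa)$ because $f\le1$.

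For $0\le k\le n-1$, let $\mathcal T_k$ be the set of types with $|\kappa|<n$ and $\kappa_1=\dots=\kappa_k=0$. Define
\[
Z_k=\sum_{\kappa\in\mathcal T_k}w(\kappa)F(\kappa)\ge1,\qquad
\pi_k(\kappa)=\frac{w(\kappa)F(\kappa)}{Z_k}\quad(\kappa\in\mathcal T_k).
\]
Then $Z_{n-1}=1$ and $Z_0=n\,\bE[\prod_{B\in\Pi}f(B)]$. Write $r=r(\kappa)=n-|\kappa|\ge1$, and for $k\ge1$ let
\[
\theta_k=\bE_{\pi_k}\Big[\frac{F(\kappa+e_k)}{F(\kappa)}\ind_{\{r>k\}}\Big]\in[0,1].
\]
Sorting $\mathcal T_{k-1}$ according to the number of cycles of length $k$, we get
\[
1+\frac{\theta_k}k\le\frac{Z_{k-1}}{Z_k}\le1+\frac{\theta_k}k+\sum_{j\ge2}\frac1{k^jj!},
\]
and therefore
\begin{equation}\label{eq:step}
\Big|\log\frac{Z_{k-1}}{Z_k}-\frac{\theta_k}k\Big|\le\frac1{k^2} .
\end{equation}

\begin{lemma}\label{lem:theta}
For $1\le k\le n-1$, we have $|\theta_k-f_k|\le3\sqrt{k/n}\,\log(en/k)$.
\end{lemma}

The theorem follows from this lemma. Indeed
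\[
\sum_{k=1}^{n-1}\frac{|\theta_k-f_k|}k\le3\int_0^1\frac{\log(e/u)}{\sqrt u}\,du=18 ,
\]
so that summing \eqref{eq:step} gives $|\log Z_0-\sum_{k<n}f_k/k|\le20$. It remains to note that $|\log n-\sum_{k<n}1/k|\le1$.

\subsection{Proof of Lemma~\ref{lem:theta}}

We may assume $k\le n/2$, since otherwise the bound exceeds $1$.

\smallskip\noindent
{\bf Step 1: adding one cycle.} Fix $\kappa$ with $F(\kappa)>0$ and $r>k$. Weight the law of the family $(B_i)$ by $\prod_if(B_i)/F(\kappa)$, which is at most $1/F(\kappa)$. List the $r$ points outside $\bigcup_iB_i$ in uniformly random order, as $\xi_1,\dots,\xi_r$. This sequence is exchangeable, and its law is at most $1/F(\kappa)$ times the law of $r$ draws without replacement from $[n]$. The mean of $f(\{\xi_1,\dots,\xi_k\})$ is $F(\kappa+e_k)/F(\kappa)$. By Lemma~\ref{lem:entropy},
\begin{equation}\label{eq:s1}
\Big|\frac{F(\kappa+e_k)}{F(\kappa)}-f_k\Big|\le\Big(\frac k{2r}\log\frac1{F(\kappa)}\Big)^{1/2}.
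\end{equation}

\smallskip\noindent
{\bf Step 2: $F(\kappa)$ is not too small.} By Jensen's inequality and $Z_k\ge1$,
\begin{equation}\label{eq:s2}
\bE_{\pi_k}\Big[\log\frac1{F(\kappa)}\Big]\le\log\sum_{\kappa\in\mathcal T_k}w(\kappa)
\le\sum_{k<j<n}\frac1j\le\log\frac nk .
\end{equation}

\smallskip\noindent
{\bf Step 3: $r$ is not too small.} We use a device familiar from upper bounds for multiplicative functions, see \cite{Ford,Hall}. If $\kappa\in\mathcal T_k$ and $|\kappa|=j\ge1$, then
\[
j\,w(\kappa)F(\kappa)=\sum_{i:\,\kappa_i\ge1}w(\kappa-e_i)F(\kappa)
\le\sum_{i:\,\kappa_i\ge1}w(\kappa-e_i)F(\kappa-e_i).
\]
For fixed $j$, the map $(\kappa,i)\mapsto\kappa-e_i$ is injective with values in $\mathcal T_k$. Summing over $\kappa$ gives $\pi_k(|\kappa|=j)\le1/j$. In particular $\pi_k(r=i)\le2/n$ for $i\le n/2$, so
\begin{equation}\label{eq:s3}
\pi_k(r\le k)\le\frac{2k}n,\qquad
\bE_{\pi_k}\Big[\frac1r\ind_{\{r>k\}}\Big]\le\frac2n+\frac2n\sum_{k<i\le n/2}\frac1i\le\frac2n\log\frac{en}k .
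\end{equation}

\smallskip\noindent
{\bf Conclusion.} Integrate \eqref{eq:s1}, and apply the Cauchy--Schwarz inequality with \eqref{eq:s2} and \eqref{eq:s3}. We obtain
\[
|\theta_k-f_k|\le\frac{2k}n+\Big(\frac kn\log\frac{en}k\,\log\frac nk\Big)^{1/2}\le3\sqrt{\frac kn}\,\log\frac{en}k ,
\]
which is the lemma. \qed

\section{The urn: proof of Theorems~\ref{thm:ballot} and~\ref{thm:WH}}\label{sec:urn}

\subsection{Reduction to cycles}

We use the combinatorial lemma of Bohnenblust and Spitzer \cite[Thm.~2.2]{Spi}. It states that, for any $v\in\bbR^n$, the law of $M_n$ under $\bP_v$ is that of $\sum_Bv(B)^-$, where $B$ runs over all the cycles of a uniform permutation of $[n]$. Identities closely related to the next lemma appear in \cite{AP}.

\begin{lemma}\label{lem:identity}
Under $\bP_v$ we have the identities in law
\begin{gather}
(U^-,U^+)\overset{(d)}=\Big(\sum_{B\in\Pi}v(B)^-,\ \sum_{B\in\Pi}v(B)^+\Big),\label{eq:id1}\\
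M_n\overset{(d)}=M_J+(S_n-S_J)^-=\max(U^-,U^+-s).\label{eq:id2}
\end{gather}
\end{lemma}

\begin{proof}
The set $A=\{\sigma(1),\dots,\sigma(J)\}$ has the law of the union of the cycles in $\Pi$. We may thus take for $\Pi$ the cycles of a uniform permutation of $A$. Given $A$, the Bohnenblust--Spitzer lemma for $(v_i)_{i\in A}$ says that $M_J$ has the law of $\sum_{B\in\Pi}v(B)^-$. In both pairs of \eqref{eq:id1} the second coordinate exceeds the first by $v(A)$, so \eqref{eq:id1} follows.

Next, $\Pi\cup\{[n]\setminus A\}$ is distributed as the set of all the cycles of a uniform permutation of $[n]$, and $v([n]\setminus A)=S_n-S_J$. The same lemma, now applied to $v$, gives \eqref{eq:id2}.
\end{proof}

With $y=x+s$, the identity \eqref{eq:id2} reads
\[
\bP_v(x+S_k\ge0\text{ for all }k\le n)=\bP_v(U^-\le x,\ U^+\le y).
\]
In view of \eqref{eq:split} and \eqref{eq:marginals}, Theorem~\ref{thm:ballot} is therefore a consequence of Theorem~\ref{thm:WH}.

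\subsection{Proof of Theorem~\ref{thm:WH}}

All the quantities in the statement are right-continuous in $x$ and $y$, so we may assume $x,y>0$. For $t\ge0$ put
\[
\Phi^\pm(t)=\sum_{k=1}^{n-1}\frac1k\,\bE_v\big[1-e^{-tS_k^\pm}\big].
\]
Apply Theorem~\ref{thm:sieve} to $f(B)=\exp(-tv(B)^--t'v(B)^+)$, and use \eqref{eq:id1}. Since at most one of $S_k^-,S_k^+$ is non-zero, we get for all $t,t'\ge0$
\begin{equation}\label{eq:laplace}
\bE_v\big[e^{-tU^--t'U^+}\big]\asymp e^{-\Phi^-(t)-\Phi^+(t')} .
\end{equation}
We invert this relation by the usual Tauberian argument for doubling functions, cf.\ \cite[\S2.10]{BGT}.

\smallskip\noindent
{\bf The marginals.} By \eqref{eq:marginals} and Lemma~\ref{lem:subadd}, for $u>0$,
\[
e^{-1}h_v^\pm(u)\le\bE_v\big[e^{-U^\pm/u}\big]\le\sum_{i\ge1}e^{1-i}h_v^\pm(iu)\le Ch_v^\pm(u).
\]
Together with \eqref{eq:laplace}, this gives
\begin{equation}\label{eq:hPhi}
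h_v^\pm(u)\asymp e^{-\Phi^\pm(1/u)} .
\end{equation}

\smallskip\noindent
{\bf The joint law.} Let $W=U^-/x+U^+/y$ and $\mathcal L(t)=\bE_v[e^{-tW}]$. By \eqref{eq:laplace} and \eqref{eq:hPhi}, we have $\mathcal L(t)\asymp h_v^-(x/t)\,h_v^+(y/t)$ for $t>0$. Lemma~\ref{lem:subadd} then gives $\mathcal L(t)\ge c_0t^{-2}\mathcal L(1)$ for all integers $t\ge1$, with an absolute $c_0>0$. On the other hand
\[
\mathcal L(t)\le\bP_v(W\le1)+e^{1-t}\mathcal L(1).
\]
Fixing an absolute integer $t$ such that $e^{1-t}\le c_0t^{-2}/2$, we find $\bP_v(W\le1)\ge c\,\mathcal L(1)$. Hence
\[
c\,\mathcal L(1)\le\bP_v(W\le1)\le\bP_v(U^-\le x,\ U^+\le y)\le\bP_v(W\le2)\le e^2\mathcal L(1).
\]
As $\mathcal L(1)\asymp h_v^-(x)h_v^+(y)$, this is the first statement.

\smallskip\noindent
{\bf Comparison with $\lambda_v^\pm$.} We treat the sign $+$, the other one being symmetric. By \eqref{eq:id1} and Theorem~\ref{thm:sieve} with $f(B)=\ind_{\{v(B)\le y\}}$,
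\[
h_v^+(y)\le\bP\big(v(B)\le y\text{ for all }B\in\Pi\big)\le Ce^{-\lambda_v^+(y)} .
\]
For the reverse bound, $h_v^+(y)\le2h_v^+(y/2)$ and \eqref{eq:hPhi} give $\Phi^+(2/y)-\Phi^+(1/y)\le C$. For every $u\ge0$ we have $1-e^{-u}\le\ind_{\{u>1\}}+e\,(e^{-u}-e^{-2u})$. With $u=S_k^+/y$ this yields
\[
\Phi^+(1/y)\le\lambda_v^+(y)+e\big(\Phi^+(2/y)-\Phi^+(1/y)\big)\le\lambda_v^+(y)+C ,
\]
and \eqref{eq:hPhi} shows that $h_v^+(y)\ge c\,e^{-\lambda_v^+(y)}$. \qed

\section{Random walks: proof of the results of Section~\ref{sec:appli}}\label{sec:walks}

\subsection{From the urn to the walk}\label{sec:transfer}

An exchangeable sequence is a mixture of urns. To use Theorem~\ref{thm:ballot}, we have to show that the exponent in \eqref{eq:ballot} is close to its value for the free walk.

Let $n\ge2$ and $m=\lfloor n/2\rfloor\ge n/3$. Let $\nu$ be a law on $\bbR^d$, and let $X=(X_1,\dots,X_n)$ have law $\nu^{\otimes n}$ under $\bP$. For $K\ge1$, we say that an exchangeable law $\bQ$ for $X$ is \emph{$K$-dominated} if there are events $E_1,E_2$ with $\bQ(E_1\cup E_2)=1$ such that:
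\begin{itemize}
\item $E_1$ is invariant under permutations of the first $m$ coordinates, and
\[
\bQ\big(E_1,\ (X_1,\dots,X_m)\in\cdot\,\big)\le K\nu^{\otimes m};
\]
\item $E_2$ has the same two properties with respect to the last $m$ coordinates.
\end{itemize}
Given a Borel set $\Gamma\subset\bbR^d$, let $\phi_k(X)$ be the fraction of the subsets $A\subset[n]$ of size $k$ such that $\sum_{i\in A}X_i\in\Gamma$. Put
\[
\Lambda(X)=\sum_{k=1}^{n-1}\frac{\phi_k(X)}k,\qquad
\bar\Lambda=\sum_{k=1}^{n-1}\frac{\bP(S_k\in\Gamma)}k .
\]

\begin{proposition}\label{prop:transfer}
If $\bQ$ is $K$-dominated, then $\bE_\bQ[e^{-\Lambda(X)}]\approx_Ke^{-\bar\Lambda}$.
\end{proposition}

\begin{proof}
Let $G$ be an event invariant under all permutations, with $\bQ(G)>0$, and let $D=\log(eK/\bQ(G))\ge1$. We claim that
\begin{equation}\label{eq:conc}
\big|\bE_\bQ[\Lambda(X)\mid G]-\bar\Lambda\big|\le7+\log D .
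\end{equation}

Write $X^\sigma=(X_{\sigma(1)},\dots,X_{\sigma(n)})$. Let $g(X)=\ind_{E_1}(X)+\ind_{E_2}(X_n,\dots,X_1)$, and let $\bar g(X)$ be the average of $g(X^\sigma)$ over all $\sigma$. The function $g$ is at most $2$ and is symmetric in the first $m$ coordinates, and $\bar g\ge1$ $\bQ$-almost surely. Sample $X$ from $\bQ(\cdot\mid G)$, then $\sigma$ with probability $g(X^\sigma)/(n!\,\bar g(X))$, and set $X'=X^\sigma$.

Given $X$, the sequence $(\sigma(1),\dots,\sigma(m))$ is exchangeable, and its law is at most twice that of draws without replacement. Also, the law of $X'$ has density $\ind_G\,g/(\bQ(G)\bar g)$ with respect to $\bQ$. Hence $(X_1',\dots,X_m')$ is exchangeable, with law at most $(2K/\bQ(G))\,\nu^{\otimes m}$. For $k\le m$, Lemma~\ref{lem:entropy} applied to each of these two sequences shows that the probability of $\{X_1'+\dots+X_k'\in\Gamma\}$ is within $\sqrt{kD/(2m)}$ of both $\bE_\bQ[\phi_k(X)\mid G]$ and $\bP(S_k\in\Gamma)$. Therefore
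\[
\big|\bE_\bQ[\phi_k(X)\mid G]-\bP(S_k\in\Gamma)\big|\le1\wedge3\sqrt{kD/n},
\]
and this bound is trivial for $k>m$. Divide by $k$ and sum. The terms $k\le n/D$ contribute at most $6$, and the others at most $1+\log D$. This proves \eqref{eq:conc}.

The lower bound follows from Jensen's inequality and \eqref{eq:conc}, with $G$ the whole space. For the upper bound, let $R=e^{\bar\Lambda-\Lambda(X)-7}$ and $t>0$. If $G=\{R>t\}$ has positive probability, \eqref{eq:conc} gives $t\le\log(eK/\bQ(G))$. So $\bQ(R>t)\le eKe^{-t}$ in all cases, and $\bE_\bQ[R]\le1+\log(eK)$.
\end{proof}

The law $\bP$ itself is $1$-dominated. Since $h_n^\pm=\bE[h_X^\pm]$, Theorem~\ref{thm:WH} and Proposition~\ref{prop:transfer} give \eqref{eq:hiid}, the case $n=1$ being trivial.

\subsection{The killed kernel: proof of Theorem~\ref{thm:kernel}}

Let $z=y-x$, and let $\bQ$ be the law of the increments of the bridge from $0$ to $z$. That is, $(X_1,\dots,X_{n-1})$ has density $p(X_1)\cdots p(X_n)/p_n(z)$, where $X_n=z-S_{n-1}$. This law is exchangeable. With respect to i.i.d.\ steps, its first $m$ increments have density $p_{n-m}(z-S_m)/p_n(z)$. Its last $n-m$ increments have density $p_m(S_m)/p_n(z)$, where $S_m=z-X_{m+1}-\dots-X_n$. By \eqref{def:K}, the events
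\[
E_1=\{p_{n-m}(z-S_m)\le Kp_n(z)\},\qquad E_2=\{p_m(S_m)\le Kp_n(z)\}
\]
cover the space, so $\bQ$ is $K$-dominated.

Apply Theorem~\ref{thm:ballot} to the urn formed by the last coordinates of $X_1,\dots,X_n$, whose sum is $y_d-x_d$. With $\Gamma=\{w\,;\,w_d\notin[-x_d,y_d]\}$, we obtain from \eqref{eq:split} and Proposition~\ref{prop:transfer} that
\[
\frac{p_n^H(x,y)}{p_n(z)}\asymp\bE_\bQ\big[e^{-\Lambda(X)}\big]\approx_Ke^{-\lambda_n^-(x_d)-\lambda_n^+(y_d)} .
\]
We conclude with \eqref{eq:hiid}. \qed

\subsection{First passage times: proof of Theorem~\ref{thm:passage}}

Let $\rho=\bP(S_n\ge-x)$ and $\bQ=\bP(\cdot\mid S_n\ge-x)$. By independence of the increments, $\bQ$ is $K$-dominated with
\[
E_1=\{S_n-S_m\ge-x/2\},\qquad E_2=\{S_m\ge-x/2\}.
\]

\smallskip\noindent
{\bf Upper bound.} We use Theorem~\ref{thm:ballot}, discard the term $\lambda^+$ in \eqref{eq:split}, and apply Proposition~\ref{prop:transfer} with $\Gamma=(-\infty,-x)$. Together with \eqref{eq:hiid} this gives
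\[
\bP(\tau_x^->n)=\rho\,\bQ(\tau_x^->n)\le C\rho\,\bE_\bQ\big[e^{-\Lambda(X)}\big]\le C\log(eK)\,\rho\,h_n^-(x).
\]

\smallskip\noindent
{\bf Lower bound.} The final height $x+S_n$ may be small under $\bQ$, so $\lambda^+$ cannot be discarded here. We average over the time horizon instead.

Let $q_j=\bP(T_->j)$. Let $\mathcal I$ be the set of times $i\ge0$ such that $S_i\ge-x$ and $S_i<S_k$ for all $k<i$; it contains $0$. The identity \eqref{eq:id2} holds for the walk, which is a mixture of urns. Hence, for $N\ge1$,
\begin{equation}\label{eq:rec}
\begin{split}
N\,\bP(\tau_x^->N)&=\sum_{k=0}^{N-1}\bP\big(M_k+(S_N-S_k)^-\le x\big)\\
&=\sum_{i,j\ge0,\ i+j<N}q_j\,\bP\big(i\in\mathcal I,\ S_{N-j}\ge-x\big).
\end{split}
\end{equation}
For the second line, we wrote $k=i+j$, where $i$ is the first time at which the minimum over $\{0,\dots,k\}$ is attained. We then removed the $j$ steps that follow time $i$. They are independent of the others, and are only required to have non-negative partial sums.

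Put $\gep=10^{-4}$, $D=\log(eK)$ and $l=\lfloor\gep n/D\rfloor$, so that $2l\le m$. Let $\mathcal N$ be the number of points of $\mathcal I$ in $\{0,\dots,l\}$, and let $V=\bE[\mathcal N]$. The Markov property gives $\bE[\mathcal N^2]\le2V^2$. By the Paley--Zygmund inequality, the event $A=\{\mathcal N\ge V/2\}$ has probability at least $1/8$. It depends only on $X_1,\dots,X_l$. Setting $\beta_N=\bP(A,\ S_N\ge-x)$, we claim that
\begin{equation}\label{eq:twosides}
\beta_{n+j}+\beta_{n-j}\ge\rho/32\qquad\text{for }0\le j\le l .
\end{equation}

One of $E_1,E_2$ has $\bQ$-probability at least $1/2$. Conditioning on it gives a law $\bQ'\le2\bQ$, under which some block of $m$ coordinates is exchangeable with law at most $2K\nu^{\otimes m}$. Permuting coordinates preserves the bound $\bQ'\le2\bQ$, so we may assume that this block contains the first $l$ and the last $l$ coordinates. By Lemma~\ref{lem:entropy}, the law of these $2l$ coordinates under $\bQ'$ is within $\sqrt{3\gep}\le1/32$ of $\nu^{\otimes2l}$. Therefore
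\begin{align*}
\beta_{n+j}&\ge\beta_n\,\bP(S_j\ge0)\ge\frac\rho2\Big(\bP(A)-\frac1{32}\Big)\bP(S_j\ge0),\\
\beta_{n-j}&\ge\rho\,\bQ(A,\ S_n-S_{n-j}<0)\ge\frac\rho2\Big(\bP(A)\,\bP(S_j<0)-\frac1{32}\Big).
\end{align*}
Adding the two lines proves \eqref{eq:twosides}.

For $0\le k\le l$, the identity \eqref{eq:rec} with $N=n+k$ gives
\[
2n\,\bP(\tau_x^->n)\ge(n+k)\,\bP(\tau_x^->n+k)\ge\frac V2\sum_{j=0}^lq_j\,\beta_{n+k-j} .
\]
Multiply by $q_k$ and sum over $k\le l$. The weights $q_jq_k$ are symmetric in $(j,k)$, so \eqref{eq:twosides} applies, and we get
\[
\bP(\tau_x^->n)\ge\frac\rho{256\,n}\,V\sum_{j=0}^lq_j .
\]
Splitting again at the first minimum, we have $V\sum_{j\le l}q_j\ge\sum_{k\le l}\bP(\tau_x^->k)$. Thus
\begin{equation}\label{eq:low}
\bP(\tau_x^->n)\ge c\,\rho\,\frac{l+1}n\,h_{l+1}^-(x).
\end{equation}
Since $h_k^-(x)$ is non-increasing in $k$ and $\gep n/D\le l+1\le n$, the lower bound follows.

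\smallskip\noindent
{\bf The case $x=0$.} Write $\rho_k=\bP(S_k\ge0)$. By \eqref{eq:hiid}, we have $jh_j^-(0)\asymp\exp(\sum_{k<j}\rho_k/k)$ for all $j\ge1$. So \eqref{eq:ladder} follows from \eqref{eq:low} once we show that
\begin{equation}\label{eq:tailsum}
\sum_{l<k<n}\rho_k/k\le C .
\end{equation}

We first check that $\rho_n\ge\rho_N/96$ whenever $2n\le N\le3n$. Condition on the unordered values of $X_1,\dots,X_N$, and let $\mu_2,\mu_4$ be their empirical central moments, so that $\mu_4\le N\mu_2^2$. Under this conditioning, $\Delta=S_n-\frac nNS_N$ is centered, with $\bE[\Delta^2]=n\mu_2\frac{N-n}{N-1}\ge n\mu_2/2$. By Hoeffding's theorem \cite[Thm.~4]{Hoe}, its fourth moment is at most the one obtained by sampling with replacement:
\[
\bE[\Delta^4]\le n\mu_4+3n^2\mu_2^2\le24\,\bE[\Delta^2]^2 .
\]
Moreover $\bE[\Delta^2]^3\le\bE[|\Delta|]^2\,\bE[\Delta^4]$ by H\"older's inequality, and $\bE[|\Delta|]^2=4\bE[\Delta^+]^2\le4\bE[\Delta^2]\,\bP(\Delta>0)$. Hence $\Delta\ge0$ with conditional probability at least $1/96$, which is also true when $\mu_2=0$. On $\{S_N\ge0\}$ we have $S_n\ge\Delta$, and the claim follows.

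For $k<n$, choose for $N$ a multiple of $k$ in $[2n,3n]$. Then $\rho_k^{N/k}\le\rho_N\le96\rho_n$. Also $\rho_n\le1/K=e^{1-D}$, so $\rho_k\le Ce^{-kD/(3n)}$. As $k>\gep n/D$ in \eqref{eq:tailsum}, that sum is at most
\[
\frac{CD}{\gep n}\sum_{k\ge1}e^{-kD/(3n)}\le\frac{3C}\gep .
\]
This completes the proof. \qed

\subsection{Proof of Corollary~\ref{cor:stable}}

We use two results from \cite{Ber}. Under the assumption of (i), $\bP(S_k-b_k>u)\sim k\bP(X_1>u)$ as $k\to\infty$ and $u/a_k\to+\infty$ \cite[Thm.~2.1]{Ber}. Under the assumption of (ii), $\bP(S_k-\lfloor b_k\rfloor=u)\sim k\bP(X_1=u)$ as $k\to\infty$ and $|u|/a_k\to+\infty$ \cite[Thm.~2.4]{Ber}.

In the remaining range we use, for (i), the convergence of $(S_k-b_k)/a_k$ to a stable law whose support is unbounded above. For (ii) we use Gnedenko's local limit theorem, the walk being aperiodic and the limit density positive. With $\psi_i(r)=L(r)r^{-\alpha-i}$, we get respectively, for all large $k$ and uniformly in $u$ and $w$,
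\begin{equation}\label{eq:free}
\bP(S_k\ge-u)\asymp_\nu k\,\psi_0\big(a_k+(u+b_k)^-\big),\qquad
p_k(w)\asymp_\nu k\,\psi_1\big(a_k+|w-b_k|\big).
\end{equation}

For $k\in\{m,n-m\}$ we have $a_k\asymp_\nu a_n$ and $b_k=b_n/2+O(a_n)$. When $\alpha=1$, the latter follows from $|b_n|/n\le a_n$ and
\[
\Big|b_k-\frac knb_n\Big|\le k\,(a_k\vee a_n)\,\bP(|X_1|>a_k\wedge a_n)=O(a_n).
\]
Consequently, for all $x$, $z$ and $w$,
\begin{gather*}
(x+b_n)^-\le2(x/2+b_k)^-+O(a_n),\\
|z-b_n|\le|w-b_m|+|z-w-b_{n-m}|+O(a_n).
\end{gather*}
By \eqref{eq:free} and Potter's bounds for $\psi_0$ and $\psi_1$, the ratios $K$ of Theorems~\ref{thm:passage} and~\ref{thm:kernel} are thus bounded by a constant depending only on $\nu$. These two theorems, combined with \eqref{eq:hiid} and \eqref{eq:free}, give (i) and (ii). \qed

\subsection{Proof of Corollary~\ref{cor:levy}}

Apply Theorems~\ref{thm:passage} and~\ref{thm:kernel} to the walk $(Y_{kt/n})_{k\ge0}$, with $n=2^j$. The ratios $K$ do not depend on $j$, and they are those in the statement.

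The paths are right-continuous and the killing region is open. So, as $j\to\infty$, the first grid time spent in that region decreases to the entrance time of $Y$. Hence the functions $h_n^\pm$ of the walk converge to $h_t^\pm$. Likewise, the event that the walk survives $n$ steps decreases to the event that $Y$ avoids the killing region during $[0,t]$. This gives (i).

In (ii), the Chapman--Kolmogorov equation shows that the killed kernels of the walks decrease with $j$. Their limit $p_t^H$ is a transition density of the killed process by dominated convergence, and it inherits the bounds. \qed

\end{document}
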